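# Distributed compression of binary sources under Hamming distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two isolated encoders observe sequences of fair bits that disagree with probability $p$, and a decoder must reproduce both sequences with bit error rate at most $D$. The minimum sum rate in this basic instance of multiterminal source coding has been an open problem since the work of Berger and Tung.

We determine it at every distortion for all $p\in[1/3,1/2]$. It equals $\log 2+h(p*D*D)-2h(D)$, the rate of separate quantization followed by binning. This formula cannot hold at every distortion if $p<0.2928$. For strongly correlated sources we find a different exact answer: if $p\le 1/20$ and $D\ge p$, it is optimal to use one encoder at a time. We also treat unequal distortions and any number of weakly dependent sources, and we find the sum rate of the two-observer binary CEO problem for all noise levels and distortions.

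The converses split the sum rate at a hidden source and reverse the channel from that source to the reproductions.

## I. Introduction

We study the doubly symmetric binary source (DSBS) with separate encoding. A memoryless source emits pairs $(X_1,X_2)$ of fair bits with $\mathbb P[X_1\ne X_2]=p\in(0,1/2]$. Encoder $j$ sees $n$ samples of $X_j$ and sends a message to a common decoder, which must reproduce that sequence with bit error rate at most $D_j$. We seek the smallest total rate, $R(D_1,D_2)$.

Slepian and Wolf [1] solved the lossless case. Wyner and Ziv [2] solved the case in which the decoder knows one source, and Berger and Yeung [3] the case in which one source is reproduced losslessly. With two positive distortions, the standard achievability result is the inner bound of Berger [4] and Tung [5]. It is tight for two Gaussian sources under squared error, as shown by Wagner et al. [6], and under logarithmic loss, as shown by Courtade and Weissman [7]. It is not tight in general [8], [9].

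Wagner and Anantharam [10] gave a general outer bound and used it to find the sum rate of a binary CEO problem with erasures. The recent preprint [11] treats two finite-alphabet sources at low distortions, and it is the closest earlier work. As far as we know, the function $D\mapsto R(D,D)$ has not been determined for any $p\in(0,1/2)$.

Our method resembles the converse of Kostina and Hassibi [12] for the Gaussian CEO problem with memory, which extends an argument of Wang et al. [13]. They split the sum rate into the information about the remote source and one conditional term per encoder, and they tie these terms together through reversed channels. The DSBS has no remote source, so we introduce one, as is done in [6], [10]. We take a hidden source that either reveals the current source symbols or erases them. After the split and the reversal, each encoder is described by the conditional mean of its bit given its message. These conditional means have zero mean and are independent under a reference measure. This property takes over the role that the estimation lemmas play in [12].

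Our main result (Corollary 1) is that
$$R(D,D)=\log 2+h(p*D*D)-2h(D)\qquad\text{for all } p\in[\tfrac13,\tfrac12],\ D\in[0,\tfrac12]. \tag{1}$$
The range of $p$ is nearly the largest possible, since (1) fails near $D=1/2$ whenever $p<1-1/\sqrt2$. The result follows from an explicit tightness condition for general $(p,D_1,D_2)$ (Theorem 2). It has a counterpart for any number of encoders (Theorem 3). We claim no novelty for tightness at sufficiently small distortions, for which see [11].

Our second result (Theorem 4) concerns strong correlation. On an explicit interval of distortions,
$$R(D,D)=\log 2-h\!\left(\frac{D-p/2}{1-p}\right). \tag{2}$$
The interval contains $[p,1/2]$ if $p\le1/20$. As $p\to0$, it starts at $p/2+O(p^2)$, and the order $p^2$ cannot be improved.

Our third result (Theorem 5) is the sum rate of the CEO problem [14] for a fair bit seen through two binary symmetric channels (BSCs), under Hamming distortion, for all values of the parameters.

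Section II contains the definitions and the general converse. Section III treats weak correlation. Section IV treats strong correlation and the CEO problem.

*Notation:* Rates are in nats, and bits take the values $\pm1$. The binary entropy function is $h$, and $a*b=a(1-b)+b(1-a)$. For $u\in[-1,1]$ and $\varepsilon\in(0,1)$,
$$C(u)=\log2-h\!\left(\tfrac{1-u}2\right)=\sum_{m\ge1}\frac{u^{2m}}{2m(2m-1)},$$
$$d(u\|\varepsilon)=C(u)-u\operatorname{artanh}\varepsilon-\tfrac12\log(1-\varepsilon^2).$$
Thus $d(u\|\varepsilon)$ is the relative entropy between bits with means $u$ and $\varepsilon$. For a vector $w$ and an index set $S$, $w_S=\prod_{j\in S}w_j$. Products of vectors are componentwise. For the DSBS, $\rho=1-2p$.

## II. Sum rate via a hidden source

### A. Overview

We define the problem for $K$ encoders, record two achievable sum rates, and prove the converse bound on which the rest of the paper is based.

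### B. Operational problem setting

Let $X=(X_1,\dots,X_K)$ be a vector of fair bits, and let $X(1),X(2),\dots$ be independent copies of it.

**Definition 1 (Code).** A code of length $n$ consists of $K$ encoders and a decoder. Encoder $j$ maps $X_j^n$ to a message $B_j\in\{1,\dots,M_j\}$. The decoder maps $B=(B_1,\dots,B_K)$ to $\hat X(1),\dots,\hat X(n)\in\{\pm1\}^K$. The sum rate is $\frac1n\sum_j\log M_j$, and the $j$th distortion is $\frac1n\sum_i\mathbb P[\hat X_j(i)\ne X_j(i)]$.

**Definition 2 (Minimum sum rate).** $R(D_1,\dots,D_K)$ is the infimum of the numbers $R$ such that, for every $\xi>0$, some code has sum rate at most $R+\xi$ and distortions at most $D_j+\xi$.

Put $\rho_S=\mathbb E[X_S]$, with $\rho_\emptyset=1$, and define
$$G(w)=\mathbb E\prod_m(1+X_mw_m)=\sum_S\rho_Sw_S,\qquad G_j(w)=\mathbb E\Big[X_j\prod_m(1+X_mw_m)\Big]=\sum_S\rho_Sw_{S\triangle\{j\}}.$$
Then $\mathbb P[X=x]=2^{-K}G(x)$. For the DSBS, $G(w)=1+\rho w_1w_2$, $G_1(w)=w_1+\rho w_2$ and $G_2(w)=w_2+\rho w_1$.

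### C. Achievable sum rates

Let $U_j$ be the output of a BSC with input $X_j$ and crossover probability $D_j$, the $K$ channels being independent. The Berger–Tung theorem ([4], [5]; see [12] for $K>2$) gives $R(D_1,\dots,D_K)\le I(X;U)$. With $\varepsilon_j=1-2D_j$,
$$I(X;U)=\sum_jC(\varepsilon_j)-2^{-K}\sum_{f\in\{\pm1\}^K}G(\varepsilon f)\log G(\varepsilon f). \tag{3}$$
For the DSBS this equals
$$C(\varepsilon_1)+C(\varepsilon_2)-C(\rho\varepsilon_1\varepsilon_2)=\log2+h(p*D_1*D_2)-h(D_1)-h(D_2). \tag{4}$$

A second scheme for the DSBS uses one encoder at a time. That encoder describes its source at rate $C(\eta)$ with distortion $(1-\eta)/2$, and the decoder uses the result as its estimate of both sources. The other distortion is then $(1-\rho\eta)/2$. Letting each encoder work half of the time gives
$$R(D,D)\le C(\eta),\qquad \eta=\frac{1-2D}{1-p},\qquad \frac p2\le D\le\frac12. \tag{5}$$
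This is the right side of (2).

### D. Converse bound

Fix $\delta\in[0,1)$ such that $G(x)\ge1-\delta$ for all $x\in\{\pm1\}^K$. The *hidden source* $Z$ takes values in $\{0\}\cup\{\pm1\}^K$, with
$$\mathbb P[Z=0]=1-\delta,\qquad \mathbb P[Z=x]=2^{-K}\big(G(x)-1+\delta\big).$$
If $Z\neq0$, let $X=Z$. If $Z=0$, let $X$ be uniform on $\{\pm1\}^K$. This gives $X$ the correct distribution. Given $Z$, the bits $X_j$ are independent with means $Z_j$.

For the DSBS we always take $\delta=\rho$. Then $Z_1=Z_2$, and we regard $Z$ as a scalar equal to $1$, $-1$, $0$ with probabilities $\rho/2$, $\rho/2$, $1-\rho$.

Call a random vector $u\in[-1,1]^K$ *admissible* if its components are independent, finitely valued and of mean zero.

**Theorem 1 (Converse bound).** *Let $\lambda_j\ge0$ and $\mathcal F\subseteq\{\pm1\}^K$. Let the real function $\ell(z,f)$ satisfy $\mathbb E\,e^{\ell(Z,f)}=1$ for every $f\in\mathcal F$, and define*
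$$\Phi(u,f)=(1-\delta)\sum_jC(u_j)+\sum_z\mathbb P[Z=z]\,\ell(z,f)\prod_j(1+z_ju_j)-\sum_j\lambda_jf_jG_j(u). \tag{6}$$
*Every code with distortions at most $D_j$ and with $\hat X(i)\in\mathcal F$ for all $i$ has sum rate at least*
$$\sum_j\lambda_j(1-2D_j)+\inf_{u\ \mathrm{admissible}}\mathbb E\Big[\min_{f\in\mathcal F}\Phi(u,f)\Big]. \tag{7}$$

### E. Proof of Theorem 1

*1) Splitting the sum rate.* Given $Z^n$, all the bits $X_j(i)$ are independent, and therefore so are the messages. Hence
$$\sum_j\log M_j\ge H(B)=I(Z^n;B)+\sum_jI(X_j^n;B_j|Z^n)\ge\sum_{i=1}^n\Big(I(Z(i);\hat X(i))+\sum_jI(X_j(i);B_j|Z^n)\Big). \tag{8}$$

*2) Reversing the channel to the decoder.* For each $f$, $\mathbb P[Z=z]e^{\ell(z,f)}$ is a probability distribution in $z$. Nonnegativity of relative entropy gives
$$I(Z(i);\hat X(i))\ge\mathbb E\,\ell(Z(i),\hat X(i)). \tag{9}$$

*3) Reversing the encoders.* Fix $i$ and condition on a value of $(Z(i'))_{i'\ne i}$. This does not change the distribution of $(X(i),Z(i))$. The other source bits are independent of that pair and of each other. So the encoders act on $X(i)$ as $K$ independent channels $\pi_j(b|x)$. Write
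$$\pi_j(b|x)=\bar\pi_j(b)\big(1+x\,u_j(b)\big),\qquad \bar\pi_j(b)=\tfrac12\big(\pi_j(b|1)+\pi_j(b|-1)\big).$$
Let $\bar{\mathbb E}$ denote expectation when the messages have distribution $\prod_j\bar\pi_j$. Under this measure, $u=(u_j(b_j))_j$ is admissible. Let $f=f(b)$ be the $i$th output of the decoder. Under our conditioning,
$$I(X_j(i);B_j|Z(i))=(1-\delta)\,\bar{\mathbb E}\,C(u_j),$$
$$\mathbb E\,\ell(Z(i),\hat X(i))=\bar{\mathbb E}\sum_z\mathbb P[Z=z]\,\ell(z,f)\prod_j(1+z_ju_j),$$
$$\mathbb E[X_j(i)\hat X_j(i)]=\bar{\mathbb E}[f_jG_j(u)].$$
The first identity holds because $X_j(i)$ is fair if $Z(i)=0$ and deterministic otherwise.

By these identities and (9), the $i$th term of (8), minus $\sum_j\lambda_j\mathbb E[X_j(i)\hat X_j(i)]$, is at least an average of quantities $\bar{\mathbb E}\,\Phi(u,f)$. Each of them is at least the infimum in (7). Average over $i$ and use $\frac1n\sum_i\mathbb E[X_j(i)\hat X_j(i)]\ge1-2D_j$. ∎

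### F. Remarks

1. Theorem 1 is a Lagrangian form of the outer bound of [10] for one particular hidden source. What is new below is the choice of $Z$ and $\ell$ and the exact solution of the minimization in (7).

2. Call a function *null* if it depends on $u$ only, not on $f$, and has mean zero for every admissible $u$. The product of $u_j$ with any function of the other components is null. In particular, $G(u)-1$ is null. If $\Phi(u,f)\ge V+\text{(a null function)}$ for all $u$ and $f$, then the infimum in (7) is at least $V$.

## III. Weakly correlated sources

### A. Minimum sum rate

**Theorem 2 (Optimality of quantization and binning).** *Consider the DSBS with $D_1,D_2\in(0,1/2)$. Put $\varepsilon_j=1-2D_j$, $\varepsilon_*=\min(\varepsilon_1,\varepsilon_2)$ and $r=\rho\varepsilon_1\varepsilon_2$. If*
$$(1-\rho)\,\varepsilon_*\operatorname{artanh}\varepsilon_*\ \ge\ (2+r-\rho^2\varepsilon_*^2)\operatorname{artanh}r, \tag{10}$$
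*then*
$$R(D_1,D_2)=\log2+h(p*D_1*D_2)-h(D_1)-h(D_2).$$

*Proof.* See Section III-C. ∎

**Corollary 1 (All distortions).** *Formula (1) holds for all $p\in[1/3,1/2]$ and $D\in[0,1/2]$. If $p<1-1/\sqrt2$, it fails for all $D<1/2$ sufficiently close to $1/2$.*

*Proof.* Let $\rho\le1/3$ and $\varepsilon=1-2D\in(0,1)$. The left side of (10) is at least $\frac23\varepsilon^2(1+\varepsilon^2/3)$. On the right side, $r\le\varepsilon^2/3$ and $r-\rho^2\varepsilon^2\le2\varepsilon^2/9$. Also $\operatorname{artanh}r\le r(1+3r^2/8)$ for $r\le1/3$. So the right side is at most
$$\tfrac23\varepsilon^2(1+\varepsilon^2/9)(1+\varepsilon^4/24)\le\tfrac23\varepsilon^2(1+\varepsilon^2/3).$$
The case $D=1/2$ is trivial, and $D=0$ follows from (4) and the monotonicity of $R$.

As $\varepsilon\to0$, the rate (4) is $\varepsilon^2+O(\varepsilon^4)$, while (5) is $2\varepsilon^2/(1+\rho)^2+O(\varepsilon^4)$. The latter is smaller if $\rho>\sqrt2-1$. ∎

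The next result extends Corollary 1 to any number of encoders. It covers, for example, Ising models with zero field and weak couplings. We have not optimized the constant.

**Theorem 3 (Any number of encoders).** *Let $K\ge2$. Suppose that $X$ and $-X$ have the same distribution and that $\sum_{S\ne\emptyset}|\rho_S|\le1/(50K)$. Then, for every $D\in[0,1/2]$, $R(D,\dots,D)$ equals (3) with $\varepsilon_j=1-2D$.*

*Proof.* See Appendix B. ∎

### B. Auxiliary lemmas

For $\varepsilon_j\in(0,1)$, write $a_j=\operatorname{artanh}\varepsilon_j$ and $c_j=\frac12\log(1-\varepsilon_j^2)$, so that $C(\varepsilon_j)=a_j\varepsilon_j+c_j$. We use the reverse of the channel from $Z$ to the Berger–Tung variables $U$:
$$\ell(z,f)=\sum_j\log(1+\varepsilon_jz_jf_j)-\log G(\varepsilon f). \tag{11}$$
It is normalized as Theorem 1 requires, since $\mathbb E\prod_j(1+Z_jw_j)=G(w)$.

**Lemma 1.** *With the choice (11),*
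$$\Phi(u,f)\ge\frac{1-\delta}2\sum_j\varepsilon_ja_j\Big(\frac{f_ju_j}{\varepsilon_j}-1\Big)^2+G(u)\sum_jc_j+J(u,f), \tag{12}$$
*where*
$$J(u,f)=-G(u)\log G(\varepsilon f)+\sum_j(a_j-\lambda_j)f_jG_j(u). \tag{13}$$

*Proof.* We have $\log(1+\varepsilon_jz_jf_j)=c_j1\{z\ne0\}+a_jz_jf_j$. For fixed $u$, the definition of $Z$ gives
$$\mathbb E\Big[1\{Z\ne0\}\prod_m(1+Z_mu_m)\Big]=G(u)-(1-\delta),\qquad \mathbb E\Big[Z_j\prod_m(1+Z_mu_m)\Big]=G_j(u)-(1-\delta)u_j.$$
Substituting into (6),
$$\Phi=(1-\delta)\sum_jd(f_ju_j\|\varepsilon_j)+G(u)\sum_jc_j+J.$$
By its power series, $C(w)$ is a convex function of $w^2$. So $C(w)\ge C(\varepsilon_j)+\frac{a_j}{2\varepsilon_j}(w^2-\varepsilon_j^2)$. Equivalently, $d(w\|\varepsilon_j)\ge\frac{a_j}{2\varepsilon_j}(w-\varepsilon_j)^2$, which is the refined Pinsker inequality of [15]. ∎

The function $J$ contains products such as $f_1f_2$, which the decoder can influence. The next lemma lets us cancel them with null functions, up to a quadratic error. Let
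$$\omega(w)=\frac{2w}{1+w^2}.$$
This function is odd, $|\omega|\le1$, and $1-\omega(w)=(w-1)^2/(1+w^2)$.

**Lemma 2.** *For real $s,t$ and $\theta_1,\theta_2\in[0,1]$, the quantity*
$$\Gamma_{\theta_1,\theta_2}(s,t)=(s-1)(t-1)+\theta_1s\big(1-\omega(t)\big)+\theta_2t\big(1-\omega(s)\big)$$
*satisfies*
$$|\Gamma_{\theta_1,\theta_2}(s,t)|\le\frac{1+\max(\theta_1,\theta_2)}2\Big((s-1)^2+(t-1)^2\Big).$$

*Proof.* See Appendix A. ∎

### C. Proof of Theorem 2

Achievability is (4). For the converse, put $\kappa=\operatorname{artanh}r$ and $c_0=\frac12\log(1-r^2)$, so that $\log G(\varepsilon f)=c_0+\kappa f_1f_2$. Apply Theorem 1 with (11), with $\mathcal F=\{\pm1\}^2$, and with
$$\lambda_1=a_1-\kappa\rho\varepsilon_2,\qquad\lambda_2=a_2-\kappa\rho\varepsilon_1.$$
These multipliers are nonnegative because $\kappa\le\min(a_1,a_2)$.

Set
$$s=f_1u_1/\varepsilon_1,\quad t=f_2u_2/\varepsilon_2,\quad \beta_j=\rho^2\varepsilon_j^2,\quad Q=(s-1)^2+(t-1)^2.$$
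Expanding (13),
$$J=-c_0G(u)+\kappa r-\kappa r(s-1)(t-1)-\kappa f_1f_2(1-\beta_1s-\beta_2t). \tag{14}$$
With $\theta_j=1-\beta_j$,
$$1-\beta_1s-\beta_2t=\Gamma_{\theta_1,\theta_2}(s,t)+\big[\theta_1s\,\omega(t)+\theta_2t\,\omega(s)-st\big].$$
Since $\omega$ is odd, $f_1f_2$ times the bracket equals
$$\theta_1\frac{u_1}{\varepsilon_1}\,\omega\Big(\frac{u_2}{\varepsilon_2}\Big)+\theta_2\frac{u_2}{\varepsilon_2}\,\omega\Big(\frac{u_1}{\varepsilon_1}\Big)-\frac{u_1u_2}{\varepsilon_1\varepsilon_2},$$
which is null. By Lemma 2, $|\Gamma_{\theta_1,\theta_2}|\le(1-\rho^2\varepsilon_*^2/2)Q$. Also $|(s-1)(t-1)|\le Q/2$, and $G(u)-1$ is null. So (12) and (14) give
$$\Phi\ge c_1+c_2-c_0+\kappa r+\frac Q2\Big[(1-\rho)\varepsilon_*\operatorname{artanh}\varepsilon_*-\kappa(2+r-\rho^2\varepsilon_*^2)\Big]+\text{(a null function)}.$$
The bracket is nonnegative by (10). Theorem 1 now yields
$$R(D_1,D_2)\ge\lambda_1\varepsilon_1+\lambda_2\varepsilon_2+c_1+c_2-c_0+\kappa r=C(\varepsilon_1)+C(\varepsilon_2)-C(r),$$
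which is (4). ∎

## IV. Strongly correlated sources and the CEO problem

### A. Optimality of one encoder at a time

**Theorem 4 (One encoder at a time).** *Consider the DSBS with $p/2<D<1/2$. Put*
$$\eta=\frac{1-2D}{1-p},\qquad a=\operatorname{artanh}\eta,\qquad\gamma=\frac{2-p}{1-p}.$$
*If*
$$2p\,\sinh^2(\gamma a/2)\le\sinh^2(a/2), \tag{15}$$
*then $R(D,D)=C(\eta)$, that is, (2) holds.*

*Proof.* See Section IV-C. ∎

The ratio $\sinh(\gamma x)/\sinh x$ increases with $x>0$ and tends to $\gamma$ as $x\to0$. So (15) holds on an interval of distortions that ends at $1/2$. The interval is nonempty when $2p\gamma^2<1$, in particular for $p\le0.11$.

**Corollary 2 (Range of validity).** *If $p\le1/20$, then (2) holds for all $D\in[p,1/2]$. For a fixed $b>0$ and all sufficiently small $p$, (2) holds for every $D\in[p/2+bp^2,1/2]$ if $b>4$, and it fails at $D=p/2+bp^2$ if $b<e^{-2}$.*

*Proof.* See Appendix C. ∎

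In the binary CEO problem, $X_1$ and $X_2$ are observations of a fair bit $X_0$ through independent BSCs with crossover probabilities $p_1$ and $p_2$. The decoder reproduces only $X_0^n$. Let $R_{\rm CEO}(D)$ be the minimum sum rate at bit error rate $D$, defined as in Definition 2.

**Theorem 5 (Two-observer binary CEO problem).** *Let $0<p_1\le p_2\le1/2$ with $p_1<1/2$. For all $D\in[p_1,1/2]$,*
$$R_{\rm CEO}(D)=\log2-h\!\left(\frac{D-p_1}{1-2p_1}\right).$$
*No distortion below $p_1$ is achievable.*

*Proof.* See Section IV-C. ∎

Thus the noisier observer never lowers the sum rate. If $p_1=p_2$, time sharing between the observers achieves every split of the sum rate, so Theorem 5 gives the entire rate region.

### B. An estimation lemma

Fix $\eta\in(0,1)$, and put $a=\operatorname{artanh}\eta$ and $c=\frac12\log(1-\eta^2)=-\log\cosh a$. Define
$$d_+(w)=d(|w|\,\|\,\eta)\,1\{|w|>\eta\},$$
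which is a convex function on $[-1,1]$.

**Lemma 3.** *Every admissible $(u_1,u_2)$ satisfies*
$$\mathbb E\big[C(u_1)+C(u_2)-a|u_1+u_2|\big]\ge c+\mathbb E\,d_+(u_1).$$

*Proof.* Let $W$ be a fair bit. Given $W$, draw $v_1$ and $v_2$ independently, with $\mathbb P[v_j=v|W]=(1+Wv)\,\mathbb P[u_j=v]$. Then $v_j$ is distributed as $u_j$, and $\mathbb E[W|v_j]=v_j$. The pair $(v_1,v_2)$ has density $1+v_1v_2$ with respect to the distribution of $(u_1,u_2)$. Moreover,
$$m:=\mathbb E[W|v_1,v_2]=\frac{v_1+v_2}{1+v_1v_2}.$$
It follows that $\mathbb E|m|=\mathbb E|u_1+u_2|$. By conditional independence,
$$\mathbb E[C(u_1)+C(u_2)]=I(W;v_1)+I(W;v_2)\ge I(W;v_1,v_2)=\mathbb E\,C(m).$$
Finally, $C(m)-a|m|=c+d(|m|\,\|\,\eta)\ge c+d_+(m)$. Since $\mathbb E[m|v_1]=v_1$, Jensen's inequality gives $\mathbb E\,d_+(m)\ge\mathbb E\,d_+(u_1)$. ∎

### C. Proofs of Theorems 4 and 5

*1) The reverse channel.* Put $\lambda_1=\lambda_2=\lambda=a/(1+\rho)$ and
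$$L=\log\frac{1-\rho e^c}{1-\rho}.$$
If $f_1=f_2$, let $\ell(z,f)=\log(1+\eta zf_1)$. This is the reverse channel of the scheme in (5). That scheme never outputs $f_1\ne f_2$, so there we are free to favor the erasure: we let $\ell(\pm1,f)=c$ and $\ell(0,f)=L$. In both cases $\mathbb E\,e^{\ell(Z,f)}=1$.

Substituting into (6),
$$\Phi=\rho c(1+u_1u_2)+(1-\rho)\big[C(u_1)+C(u_2)-\Psi\big],\qquad
\Psi=\begin{cases}af_1(u_1+u_2),&f_1=f_2,\\ \lambda f_1(u_1-u_2)-L,&f_1\ne f_2.\end{cases} \tag{16}$$

*2) Proof of Theorem 4.* Achievability is (5). For the converse, we first show that
$$2\lambda|w|-L\le d_+(w),\qquad w\in[-1,1]. \tag{17}$$
Since $a+2\lambda=\gamma a$, condition (15) is equivalent to $(1-\rho)\cosh(a+2\lambda)\le\cosh a-\rho$. Combining this with the variational formula for relative entropy,
$$2\lambda|w|-d(|w|\,\|\,\eta)\le\log\frac{\cosh(a+2\lambda)}{\cosh a}\le L.$$
This is (17) for $|w|\ge\eta$. The case $|w|<\eta$ follows from the case $|w|=\eta$.

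Since $\lambda\le a$, we have $\lambda|u_1-u_2|\le a|u_1+u_2|+2\lambda|u_1|$. By (17), $\Psi\le a|u_1+u_2|+d_+(u_1)$ for every $f$. Lemma 3 and (16) then give
$$\mathbb E\min_f\Phi\ge\rho c+(1-\rho)c=c.$$
By Theorem 1, $R(D,D)\ge2\lambda(1-2D)+c=a\eta+c=C(\eta)$. ∎

*3) Proof of Theorem 5.* Let $\alpha=1-2p_1$ and $\eta=(1-2D)/\alpha$, so that the claimed rate is $C(\eta)$. The first observer achieves it alone by describing $X_1^n$ with distortion $(1-\eta)/2$.

For the converse we may assume $p_2=p_1$. Indeed, an observer with noise level $p_1$ can simulate a noisier one by flipping its bits at random, and some fixed pattern of flips does at least as well as the average.

Then $(X_1,X_2)$ is a DSBS with $\rho=\alpha^2$, and
$$\mathbb E[X_0|X_1,X_2]=\frac{\alpha(X_1+X_2)}{1+\rho}. \tag{18}$$
The mean absolute value of (18) is $\alpha$, so no distortion below $p_1$ is achievable.

Let $p_1<D<1/2$. Regard a CEO code with distortion $D'$ as a DSBS code with $\hat X_1=\hat X_2=\hat X_0$. By (18), its two distortions satisfy
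$$\sum_j(1-2D_j)=\frac{(1+\rho)(1-2D')}\alpha.$$
Apply Theorem 1 with $\mathcal F=\{f:f_1=f_2\}$. Only the first case of (16) occurs, so Lemma 3 gives $\mathbb E\min_f\Phi\ge c$ with no restriction on $\rho$. The sum rate is therefore at least $a(1-2D')/\alpha+c$, which equals $C(\eta)$ at $D'=D$. The endpoints follow by monotonicity. ∎

## V. Conclusion

We determined the minimum sum rate of the DSBS at every common distortion level for $p\ge1/3$ (Corollary 1), with extensions to unequal distortions (Theorem 2) and to more encoders (Theorem 3). For $p\le1/20$, we determined it at all $D\ge p$ (Corollary 2). We also found the sum rate of the two-observer binary CEO problem for all parameter values (Theorem 5).

The DSBS problem is not fully solved. For $p<1/3$, our results leave open the distortions that satisfy neither (10) nor (15). We also do not determine the rate region away from its face of minimum sum rate. We conjecture that (1) holds for all $p\ge1-1/\sqrt2$. For smaller $p$, the natural candidate is time sharing between (4) and (5). These two schemes have different reverse channels, so a matching converse appears to need a further idea.

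## Appendix A. Proof of Lemma 2

Let $x=s-1$, $y=t-1$, $Q=x^2+y^2$, and
$$A=\frac{sy^2}{1+t^2},\qquad A'=\frac{tx^2}{1+s^2}.$$
By symmetry, assume $\theta_1\ge\theta_2$. Then
$$\Gamma_{\theta_1,\theta_2}=(1-\theta_1)\,xy+(\theta_1-\theta_2)(xy+A)+\theta_2(xy+A+A').$$
Since $|xy|\le Q/2$, it suffices to prove $|xy+A|\le Q$ and $|xy+A+A'|\le Q$.

*Lower bounds.* If $s\ge0$, then $A\ge0$. If $s<0$, then $A\ge2s\ge-x^2/2$, because $y^2\le2(1+t^2)$ and $x^2\ge4|s|$. Likewise $A'\ge-y^2/2$. Together with $xy\ge-Q/2$, this proves both lower bounds.

*Upper bound on $xy+A$.* Let $k=s/(1+t^2)$, so that $A=ky^2$. If $k\le1/4$, then $xy+A\le Q/2+y^2/4\le Q$. If $k>1/4$, write $A=sy^2-kt^2y^2$ to get
$$xy+A=y^2+x(ty)-k(ty)^2\le y^2+\frac{x^2}{4k}\le Q.$$
By symmetry, $xy+A'\le Q$ as well.

*Upper bound on $xy+A+A'$.* If $t\le0$ then $A'\le0$, and if $s\le0$ then $A\le0$. In these cases the previous step applies.

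Suppose $s,t>0$. Put $\sigma=s+t$ and $q=st\le\sigma^2/4$, and let
$$M=(1+s^2)(1+t^2)=\sigma^2+(1-q)^2.$$
Using $xy+A+A'=1+st-s\omega(t)-t\omega(s)$, we find
$$N:=M\,(Q-xy-A-A')=M(\sigma-1)^2-(\sigma+1)(\sigma-1)q+(2-3q)q^2.$$
We must show $N\ge0$.

First let $q\le2/5$. Viewing $N$ as a quadratic form in $(\sigma-1,q)$, it suffices to check $4M(2-3q)\ge(\sigma+1)^2$.

- If $\sigma\le1$, then $q\le1/4$, and the left side is at least $5(\sigma^2+9/16)\ge2\sigma^2+2\ge(\sigma+1)^2$.
- If $\sigma\ge1$, the left side is at least $\frac{16}5(\sigma^2+9/25)\ge3\sigma^2+1\ge(\sigma+1)^2$.

Now let $q>2/5$. Then $\sigma\ge2\sqrt q>(6+2\sqrt2)/7$. On this range, with $q$ fixed,
$$\frac{\partial N}{\partial\sigma}\ge2\sigma\big((\sigma-1)^2+\sigma(\sigma-1)-q\big)\ge2\sigma\big(\tfrac74\sigma^2-3\sigma+1\big)\ge0.$$
So it suffices to treat $\sigma=2\sqrt q$, that is, $s=t$. There $xy+A+A'=x^2(1+\omega(s))\le2x^2=Q$. ∎

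## Appendix B. Proof of Theorem 3

Achievability is (3). As in Corollary 1, it suffices to prove the converse for $\varepsilon=1-2D\in(0,1)$. Take $\delta=\sum_{S\ne\emptyset}|\rho_S|$ and the reverse channel (11), and write $a,c$ for the common values of $a_j,c_j$. Put
$$\sigma_j=f_ju_j,\qquad s_j=\sigma_j/\varepsilon,\qquad Q=\sum_j(s_j-1)^2.$$
For a multi-affine polynomial, $\|\cdot\|$ denotes the sum of the absolute values of its coefficients. This norm is submultiplicative on functions of $f\in\{\pm1\}^K$.

*1) Expansion of $J$.* By symmetry, $\rho_S=0$ when $|S|$ is odd. Hence $\|G(\varepsilon f)-1\|\le\delta\varepsilon^2$. The power series of the logarithm gives
$$\log G(\varepsilon f)=\sum_{|S|\text{ even}}\kappa_Sf_S,\qquad\sum_S|\kappa_S|\le2\delta\varepsilon^2.$$
Choose $\lambda_j=a-\mu_j$, where $\mu_j=\sum_{S\ni j}\rho_S\kappa_S\varepsilon^{|S|-1}$. Then $|\mu_j|\le2\delta^2\varepsilon^2$, so $\lambda_j\ge0$.

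We have $G(u)=\sum_S\rho_S\sigma_Sf_S$ and $f_jG_j(u)=\sum_S\rho_S\sigma_{S\triangle\{j\}}f_S$. So (13) takes the form
$$J=\sum_{|T|\text{ even}}f_TJ_T(\sigma),\qquad\sum_T\|J_T\|\le2\delta\varepsilon^2(1+\delta)(1+K\delta)\le3\delta\varepsilon^2,$$
with each $J_T$ multi-affine. In particular,
$$J_\emptyset(\sigma)=-\sum_S\rho_S\kappa_S\sigma_S+\sum_j\mu_j\sigma_j.$$
By the choice of $\mu_j$, its gradient vanishes at $\sigma^*=(\varepsilon,\dots,\varepsilon)$.

On $[-1,1]^K$, each $J_T$ differs from its affine approximation at $\sigma^*$ by at most
$$\tfrac12\|J_T\|\Big(\sum_j|\sigma_j-\varepsilon|\Big)^2\le\tfrac K2\|J_T\|Q.$$
That affine approximation, as a polynomial in $\sigma$, has norm at most $2K\|J_T\|$.

*2) Cancelling the affine terms.* Fix an even set $T\ne\emptyset$ and distinct $i,j\in T$. We claim that $f_T$ and each $f_T\sigma_m$ are within $3Q$ of a null function.

Any product of factors $\omega(s_m)$ with distinct indices is within $Q$ of $1$. Let
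$$N_0=\big(s_i\omega(s_j)+s_j\omega(s_i)-s_is_j\big)\prod_{m\in T\setminus\{i,j\}}\omega(s_m).$$
Its first factor is $1-\Gamma_{1,1}(s_i,s_j)$, so $|1-N_0|\le2Q$ by Lemma 2. Next define $N_m$ as follows.

- For $m\in T$, let $N_m=\sigma_m\prod_{m'\in T\setminus\{m\}}\omega(s_{m'})$. Then $|\sigma_m-N_m|\le Q$.
- For $m\notin T$, let $N_m=|\sigma_m|N_0$. Since $|\sigma_m|-\sigma_m\le(s_m-1)^2$, we have $|\sigma_m-N_m|\le3Q$.

Each of $N_0,N_1,\dots,N_K$ is odd in every variable indexed by $T$ and even in every other variable. So its product with $f_T$ depends on $u$ only. That product is a sum of terms that are each linear in some component of $u$, and hence it is null. This proves the claim.

*3) Conclusion.* By steps 1 and 2,
$$J\ge J_\emptyset(\sigma^*)-7KQ\sum_T\|J_T\|+\text{(a null function)}\ge J_\emptyset(\sigma^*)-21K\delta\varepsilon^2Q+\text{(a null function)}.$$
Since $a\ge\varepsilon$ and $21K\delta\le0.42<(1-\delta)/2$, Lemma 1 gives $\Phi\ge Kc+J_\emptyset(\sigma^*)+\text{(a null function)}$. By Theorem 1,
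$$R(D,\dots,D)\ge\varepsilon\sum_j\lambda_j+Kc+J_\emptyset(\sigma^*)=KC(\varepsilon)-\sum_S\rho_S\kappa_S\varepsilon^{|S|}.$$
By Parseval's identity, this equals (3). ∎

## Appendix C. Proof of Corollary 2

The function $e^{-y}\sinh(y)/y$ decreases for $y>0$. So $\sinh(\gamma a/2)\le\frac\gamma2e^{(\gamma-2)a/2}\sinh a$, and (15) holds whenever
$$\gamma^2e^{pa/(1-p)}\,p\,(1+\cosh a)\le1. \tag{19}$$

At $D=p$, we have $e^{2a}=(2-3p)/p$ and $\cosh a=(1-p)/\sqrt{p(2-3p)}\le1/\sqrt{2p}$. The left side of (19) is then at most
$$\gamma^2\,(2/p)^{p/(2-2p)}\,\big(p+\sqrt{p/2}\big).$$
All three factors increase with $p$, and their product at $p=1/20$ is less than $0.97$. Since (15) persists as $D$ increases, the first claim follows.

Now let $D=p/2+bp^2$ and $p\to0$. Then $a=\log(1/p)-\frac12\log b+o(1)$, and the left side of (19) tends to $2/\sqrt b$. This proves the claim for $b>4$.

Finally, suppose that (2) holds at this $D$. The function $R(D,D)$ is convex by time sharing, and it touches its differentiable upper bound (5) at $D$. So the tangent to (5) at $D$ is a supporting line of $R$. Evaluating that line at zero distortion, where $R(0,0)\le\log2+h(p)$ by (4), gives
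$$\frac{pa}{1-p}-\log(1+e^{-2a})\le h(p).$$
Since $h(p)=p\log(e/p)+O(p^2)$ and $e^{-2a}=O(p^2)$, this inequality is violated for all small $p$ if $b<e^{-2}$. ∎
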